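\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{thmzero}{Theorem 0}
\newtheorem*{assG}{Assumption G}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\Piic}{\mathbb P_{\mathsf{IIC}}}
\newcommand{\Eiic}{\mathbb E_{\mathsf{IIC}}}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Fc}{\mathcal F}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\1}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Random walk on the incipient infinite cluster of the FK-Ising model}
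\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Alexander--Orbach conjecture for the critical FK-Ising model above its upper critical dimension. For the nearest-neighbour model on $\Zd$ and every $d\ge7$, simple random walk on the incipient infinite cluster has spectral dimension $4/3$. It leaves intrinsic balls of radius $r$ in time of order $r^3$, and Euclidean balls in time of order $r^6$. The intrinsic results also cover long-range models. In the upper critical dimension $d=6$ we show that the annealed return probability is $n^{-2/3}$ up to logarithmic factors. The proofs use neither the lace expansion nor the BK inequality.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper is about simple random walk on large critical clusters of the FK-Ising model, the dependent percolation model that encodes the correlations of the Ising ferromagnet. As usual, a large critical cluster is represented by its local limit, the \emph{incipient infinite cluster} (IIC).

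Alexander and Orbach \cite{AO} predicted that the return probability of a walk on a critical percolation cluster decays like $n^{-2/3}$, so that the spectral dimension is $4/3$. The prediction is expected to be correct from the upper critical dimension $6$ onwards. For Bernoulli percolation it was proved by Kozma and Nachmias \cite{KN}. Their proof needs input from the lace expansion, which on the nearest-neighbour lattice is available for $d\ge11$ \cite{FH}.

The clusters of the FK-Ising model also have upper critical dimension $6$, although the spins have upper critical dimension $4$. This was conjectured in \cite{CCMS} and established at the level of the one-arm probability in \cite{EGPS}. To our knowledge, the behaviour of the walk has not been determined for this model in any dimension. The obstacle is dependence. The BK inequality is not available, and a partly explored cluster imposes a wired boundary condition that helps it to keep growing.

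\subsubsection*{Our contribution.}
\begin{enumerate}
\item We prove the Alexander--Orbach conjecture for the nearest-neighbour FK-Ising model in every dimension $d\ge7$, and we find the exit times from intrinsic and Euclidean balls.
\item We determine the intrinsic one-arm probability. Our upper bounds on it, and on the cluster size, hold for clusters grown from an arbitrary finite wired set.
\item We obtain the intrinsic results for long-range models, including examples in $d=1,2,3$.
\item We prove the annealed form of the conjecture in dimension $d=6$.
\end{enumerate}

The next theorem collects the nearest-neighbour results. Here $p_n$ is the heat kernel of the walk, and $T_{B_r}$ and $T_{\Lambda_r}$ are its exit times from the intrinsic ball of radius $r$ and from the box $[-r,r]^d$.

\begin{thmzero}
Let $\Piic$ be the IIC measure of the nearest-neighbour FK-Ising model on $\Zd$. If $d\ge7$, then $\Piic$-a.s.,
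\[
\lim_{n\to\infty}\frac{\log p_{2n}(0,0)}{\log n}=-\frac23,\qquad
\lim_{r\to\infty}\frac{\log E^0_\omega T_{B_r}}{\log r}=3,\qquad
\lim_{r\to\infty}\frac{\log E^0_\omega T_{\Lambda_r}}{\log r}=6 .
\]
If $d=6$, then $\log\Eiic[p_{2n}(0,0)]/\log n\to-2/3$.
\end{thmzero}

For $d=6$ we do not obtain an almost sure lower bound on $p_{2n}(0,0)$. We prove nothing about the nearest-neighbour model in $d\le5$.

\subsection{The FK-Ising model}

\subsubsection*{Interactions.}
Let $J\colon\Zd\to[0,\infty)$ be symmetric, with $J(0)=0$ and $0<|J|:=\sum_xJ(x)<\infty$. We make $\Zd$ into a graph whose edges are the pairs $e=\{x,y\}$ with $J_e:=J(x-y)>0$. For $\beta\ge0$ put
\[
p_e=1-e^{-2\beta J_e},\qquad t_e=\tanh(\beta J_e)=\frac{p_e}{2-p_e}.
\]
On a finite subgraph $G$, the measure $\phi_{G,\beta}$ gives a set $\omega$ of open edges a probability proportional to $2^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e)$, where $k(\omega)$ is the number of clusters. For a finite vertex set $A$, the measure $\phi^A_{G,\beta}$ is defined in the same way after the vertices of $A$ have been identified, or \emph{wired}. For infinite $G$ we take the increasing limit along finite subgraphs. We omit $G$ when $G=\Zd$, and omit $\beta$ when it is clear.

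We write $\Cc(A)$ for the set of vertices connected to $A$, and $\Cc=\Cc(\{0\})$. Let
\[
\tau_\beta(x,y)=\phi_\beta(x\conn y),\qquad \chi(\beta)=\sum_x\tau_\beta(0,x),\qquad \beta_c=\sup\{\beta:\chi(\beta)<\infty\}.
\]
The function $\tau_\beta$ is the Ising two-point function. Put $\jb x=1\vee\|x\|_\infty$.

\begin{assG}
We have $\beta_c<\infty$, and there are $\alpha\in(0,2]$ with $d\ge3\alpha$ and $C<\infty$ such that
\[
J(x)\le C\jb x^{-d-\alpha}\quad\text{and}\quad\tau_\beta(0,x)\le C\jb x^{\alpha-d}\qquad(x\in\Zd,\ \beta<\beta_c).
\]
\end{assG}

This assumption is in force throughout. By the infrared bound \cite{FSS,FILS}, in the pointwise form given in \cite[Section 3]{Pan1}, it holds in the following cases.
\begin{itemize}
\item The \emph{nearest-neighbour model} $J(x)=\1\{\|x\|_1=1\}$, with $\alpha=2$ and $d\ge6$.
\item The \emph{long-range model} $J(x)=\|x\|_1^{-d-\alpha}$, with $\alpha\in(0,2)$ and $d\ge3\alpha$.
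\end{itemize}

\subsubsection*{The IIC measure.}
Following \cite{HJ,HHH}, for $\beta<\beta_c$ we set
\begin{equation}\label{e:Q}
\Q_\beta(F)=\frac1{\chi(\beta)}\sum_{x\in\Zd}\phi_\beta\big(F\cap\{0\conn x\}\big).
\end{equation}
We let $\Piic$ be any weak limit point of $\Q_\beta$ as $\beta\uparrow\beta_c$. Limit points exist by compactness, and our results hold for all of them. We shall see that $\Cc$ is $\Piic$-a.s.\ infinite and locally finite. For the nearest-neighbour model, Panis \cite{Pan2} showed that the limit exists and equals $\lim_{|x|\to\infty}\phi_{\beta_c}(\,\cdot\mid0\conn x)$.

\subsubsection*{Random walk.}
Let $d_\omega$ be the graph distance in $\omega$. Put $B_r(A)=\{y:d_\omega(A,y)\le r\}$ and $\partial B_r(A)=\{y:d_\omega(A,y)=r\}$, and omit $A$ when $A=\{0\}$. Let $\Lambda_r=[-r,r]^d\cap\Zd$. We write $P^x_\omega$ and $E^x_\omega$ for the law and expectation of discrete-time simple random walk $(X_n)$ on $\Cc$ started at $x$. Its heat kernel is $p_n(x,y)=P^x_\omega(X_n=y)/\deg_\omega(y)$, and $T_D$ is its exit time from $D$.

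Positive random variables $Y_n$ are \emph{of order} $a_n$ if both $(Y_n/a_n)_{n\ge1}$ and $(a_n/Y_n)_{n\ge1}$ are tight.

\subsection{Main results}

\subsubsection*{Results for intrinsic distances.}

\begin{theorem}[Size and depth of critical clusters]\label{th:exp}
If $d>3\alpha$, then for $n,r\ge1$,
\[
\phi_{\beta_c}(|\Cc|\ge n)\asymp n^{-1/2}\qquad\text{and}\qquad\phi_{\beta_c}(\partial B_r\ne\varnothing)\asymp r^{-1}.
\]
\end{theorem}

\begin{theorem}[The Alexander--Orbach conjecture]\label{th:AO}
Let $d>3\alpha$.
\begin{itemize}
\item[(a)] Under $\Piic$, $p_{2n}(0,0)$ is of order $n^{-2/3}$ and $E^0_\omega T_{B_r}$ is of order $r^3$. Under the annealed law $\int P^0_\omega(\cdot)\,\Piic(d\omega)$, $1+d_\omega(0,X_n)$ is of order $n^{1/3}$.
\item[(b)] There is $\kappa<\infty$ such that $\Piic$-a.s., for every $x\in\Cc$ and all large $n$ and $r$,
\[
(\log n)^{-\kappa}\le n^{2/3}p_{2n}(x,x)\le(\log n)^\kappa,\qquad(\log r)^{-\kappa}\le r^{-3}E^x_\omega T_{B_r}\le(\log r)^\kappa .
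\]
\end{itemize}
\end{theorem}

\subsubsection*{Results for extrinsic distances.}

\begin{theorem}[Exit times from boxes]\label{th:ext}
For the nearest-neighbour model with $d\ge7$, $E^0_\omega T_{\Lambda_R}$ is of order $R^6$ under $\Piic$, and $\log E^0_\omega T_{\Lambda_R}/\log R\to6$ $\Piic$-a.s.
\end{theorem}

\subsubsection*{Results in the upper critical dimension.}

\begin{theorem}[Return probability in six dimensions]\label{th:six}
For the nearest-neighbour model with $d=6$ there is $\kappa<\infty$ such that, for all large $n$,
\[
(\log n)^{-\kappa}\le n^{2/3}\,\Eiic[p_{2n}(0,0)]\le(\log n)^\kappa .
\]
Moreover, $\Piic$-a.s., $p_{2n}(0,0)\le n^{-2/3}(\log n)^{\kappa+2}$ for all large $n$.
\end{theorem}

Theorem 0 follows from the last three theorems.

\subsection{Discussion}

\subsubsection*{Literature.}
Barlow, J\'arai, Kumagai and Slade \cite{BJKS} reduced the conjecture to estimates on volume and effective resistance, and verified these for oriented percolation. Kumagai and Misumi \cite{KM} gave a general version of this reduction. After the work of Kozma and Nachmias, Heydenreich, van der Hofstad and Hulshof \cite{HHH} treated Bernoulli percolation under the strong triangle condition, including long-range models and Euclidean balls. Scaling limits in the Bernoulli case are the subject of \cite{BH,SL}. For level sets of the metric-graph Gaussian free field, see \cite{GN,GJ}.

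The closest work on the FK-Ising model is the construction of the IIC by Panis \cite{Pan2} and the computation of Euclidean one-arm exponents by van Engelenburg, Garban, Panis and Severo \cite{EGPS}. For the nearest-neighbour model, the first estimate of Theorem \ref{th:exp} belongs to the mean-field picture of \cite{EGPS}, and we do not claim it as new. What we need is its extension to wired sets, which we prove from scratch. Results of \cite{EGPS} enter only in Theorem \ref{th:ext}.

\subsubsection*{Overview of the proofs.}
The strategy is that of \cite{HHH}. One works with $\Q_\beta$ and cuts the connection from $0$ to $x$ into pieces. The last piece cancels the factor $1/\chi(\beta)$, and the others produce convolutions of two-point functions. Resistance is bounded from below by counting backbone edges that lie in series.

In \cite{HHH} the cutting is done with the BK inequality. We use instead Aizenman's random path representation of the Ising model \cite{Aiz,AF}, together with the coupling between the FK-Ising model and random even subgraphs \cite{GrJa,LW,ADTW}. Given the path, the rest of the configuration can be compared from above and from below with unconditioned FK-Ising models (Section \ref{s:bb}).

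The lower comparison shows that a path of length $\ell$ carries about $\ell^2$ vertices. This gives a bound on the cluster size that is linear in the size of the wired set, which is the form needed to run the recursion of \cite{KN} (Section \ref{s:wired}). The upper comparison shows that few edges of the path are bypassed by long shortcuts, and this gives the resistance bound (Section \ref{s:int}). In six dimensions the sum controlling shortcuts diverges, and we count pivotal edges by means of capacity instead (Section \ref{s:six}). Relations between the Simon--Lieb inequality and capacity also appear in \cite{PS}, for Bernoulli percolation.

\section{Notation, known results and the main estimate}

Constants $c,C\in(0,\infty)$ depend only on $d$, $J$ and $\alpha$. In particular, they do not depend on $\beta<\beta_c$ or on the subgraph $G$. We write $V(D)=\sum_{x\in D}\deg_\omega(x)$, and $\Reff$ for effective resistance in $\Cc$ with unit conductances.

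We use the following standard properties \cite{Gri}. The measure $\phi^A_{G,\beta}$ is stochastically increasing in $G$, $A$ and $\beta$. Given all other edges, $e$ is open with probability $p_e$ if its endpoints are otherwise connected, and with probability $t_e$ if not. Given the states of the edges touching a finite set, the remaining edges form an FK-Ising model with the induced wiring (the domain Markov property). Finally, $\phi_\beta\to\phi_{\beta_c}$ as $\beta\uparrow\beta_c$.

Put $g(x)=\jb x^{\alpha-d}$ and $K=g*g$. Elementary convolution estimates give
\begin{equation}\label{e:conv}
K(x)\asymp\jb x^{2\alpha-d},\qquad J*K\le CK,\qquad (g*K)(x)\le C\jb x^{3\alpha-d}\ \text{ if }d>3\alpha .
\end{equation}
The function $\chi$ is continuous on $[0,\beta_c)$, with $\chi(0)=1$, and diverges at $\beta_c$. Since $\sum_xg(x)^2<\infty$, the bubble condition holds, and therefore \cite{Aiz,AG,AF2}
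\begin{equation}\label{e:chi}
\chi(\beta)\le C/(\beta_c-\beta).
\end{equation}
For the nearest-neighbour model we shall also use, in Sections \ref{s:ext} and \ref{s:six} respectively,
\begin{align}
\phi_{\beta_c}(0\conn\Lambda_R^c)&\le CR^{-2}&&\text{for }d\ge7\quad\text{\cite{EGPS}},\label{e:arm}\\
\tau_{\beta_c}(0,x)&\ge c\jb x^{2-d}&&\text{for }d\ge5\quad\text{\cite{DP}}.\label{e:low}
\end{align}

\begin{defn}[Good radii]
A radius $r\ge1$ is $\lambda$-\emph{good} if $\lambda^{-1}r^2\le V(B_r)\le\lambda r^2$ and $\Reff(0,B_r^c)\ge r/\lambda$.
\end{defn}

\begin{theorem}[Radii are typically good]\label{th:good}
If $d>3\alpha$, there is $q\in(0,1]$ such that, for all $r,\lambda\ge1$,
\[
\Piic(r\text{ is $\lambda$-good})\ge1-C\lambda^{-q}.
\]
\end{theorem}

By \cite[Proposition 1.3 and Theorem 1.5]{KM}, every infinite, connected, locally finite random rooted graph that obeys this bound satisfies both conclusions of Theorem \ref{th:AO}. The further condition in \cite{KM} on $\Reff(0,y)$ is automatic, because $\Reff\le d_\omega$. So Theorem \ref{th:AO} follows from Theorem \ref{th:good}. It is enough to prove the latter for integer $r$ and large $\lambda$.

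\section{The backbone decomposition}\label{s:bb}

Throughout this section $\beta<\beta_c$. Enumerate the edges at each vertex in a translation-invariant way. Given a set $\eta$ of edges of $G$, let a walker move as follows. At its current vertex it inspects, in order, those edges of $G$ that it has not inspected before, until it finds one in $\eta$. It then crosses that edge.

A path $\gamma=(\gamma_0,\dots,\gamma_n)$, of length $|\gamma|=n\ge0$, is \emph{admissible} in $G$ if it can arise as the first $n$ steps of this procedure. It may repeat vertices, but not edges. All sums over paths are over admissible paths. The set $\tilde\gamma$ of inspected edges is finite and is determined by $\gamma$ and $G$. It contains the edges of $\gamma$, and each of its edges has an endpoint on $\gamma$. Writing $\tilde\gamma=\{e_1,\dots,e_k\}$ and $e_i=\{u_i,v_i\}$, define
\begin{equation}\label{e:rho}
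\rho_G(\gamma)=\prod_{e\in\gamma}t_e\,\prod_{i=1}^k\Big(1+t_{e_i}\,\phi_{G\setminus\{e_1,\dots,e_i\}}(u_i\conn v_i)\Big)^{-1}.
\end{equation}
Define $\rho^A_G$ in the same way with $A$ wired. The next two lemmas are versions of classical facts \cite{Aiz,AF,GrJa,ADTW}, and we prove them together.

\begin{lemma}[Decomposition]\label{l:dec}
For a vertex $x$ and a finite non-empty set $A$,
\[
\phi^A_G\big(\,\cdot\,\cap\{x\conn A\}\big)=\sum_\gamma\rho^A_G(\gamma)\,\P_\gamma(\cdot),
\]
where $\gamma$ runs over the paths from $x$ that meet $A$ exactly in their last vertex. Under $\P_\gamma$, the edges of $\gamma$ are open, the edges of $\tilde\gamma\setminus\gamma$ are open independently with probabilities $t_e$, and the remaining edges form an independent configuration $\omega'$ with law $\phi^A_{G\setminus\tilde\gamma}$.
\end{lemma}

\begin{lemma}[Sums of weights]\label{l:sum}\leavevmode
\begin{itemize}
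\item[(a)] For a concatenation, $\rho_G(\gamma\gamma')=\rho_G(\gamma)\rho_{G\setminus\tilde\gamma}(\gamma')$. Also $\rho^A_G\le\rho_G$, and $\rho_G(\gamma)\le\rho_H(\gamma)$ if $\gamma$ lies in a subgraph $H\subset G$.
\item[(b)] The sum of $\rho_G(\gamma)$ over all paths from $x$ to $y$ is at most $C\tau_\beta(x,y)$.
\item[(c)] Let $\ell\ge1$ and $\beta_\ell=\beta_c(1-\frac1{2\ell})$. The sum in (b), restricted to $|\gamma|\le\ell$, is at most $C\tau_{\beta_\ell}(x,y)$. Hence the paths from $x$ of length at most $\ell$ have total weight at most $C\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $G$ is finite. Let $Z^B(G)$ be the sum of $\prod_{e\in\eta}t_e$ over the edge sets $\eta$ whose set of odd vertices is $B$, and let $Z=Z^\varnothing$. Sample $\eta$ with these weights and add every edge $e$ independently with probability $t_e$. Take $B=\varnothing$ or $B=\{x,y\}$. A configuration $\omega$ contains $2^{|\omega|+k(\omega)-|V(G)|}$ possible sets $\eta$, unless $B=\{x,y\}$ and $x\not\conn y$, in which case it contains none. Since $p_e/(1-p_e)=2t_e/(1-t_e)$, the result has law $\phi_G$ or $\phi_G(\cdot\mid x\conn y)$ respectively, and $\phi_G(x\conn y)=Z^{\{x,y\}}(G)/Z(G)$. In particular,
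\[
Z(G)=Z(G\setminus e)\big(1+t_e\phi_{G\setminus e}(u\conn v)\big)\qquad\text{for }e=\{u,v\}.
\]
Thus $\rho_G(\gamma)=\prod_{e\in\gamma}t_e\cdot Z(G\setminus\tilde\gamma)/Z(G)$. So \eqref{e:rho} does not depend on the order of the $e_i$, and by taking limits the same is true for infinite $G$.

Let $B=\{x,y\}$. By parity, the walker started at $x$ can continue until it first reaches $y$. It traces $\gamma$ precisely when $\eta$ is the union of $\gamma$ and an even subgraph of $G\setminus\tilde\gamma$. This proves Lemma \ref{l:dec} for finite $G$ and $A=\{y\}$. For general $A$, apply the same argument to the wired graph.

Part (a) follows from \eqref{e:rho} and monotonicity; for the last claim, list the edges of $\tilde\gamma\cap H$ first.

For (b), let $G$ be finite. The paths from $x$ stopped on first reaching $y$ have total weight $\phi_G(x\conn y)$. The non-trivial paths from $y$ stopped on first returning to $y$ have total weight equal to the probability that the even subgraph has an edge at $y$. This is at most $1-\prod_{e\ni y}(1+t_e)^{-1}\le1-e^{-\beta_c|J|}$. Now cut a general path at its visits to $y$, use (a), and sum a geometric series. Fatou's lemma extends (b) to infinite $G$.

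For (c) we may assume that $\beta>\beta_\ell$. By concavity $t_e(\beta)\le(\beta/\beta_\ell)t_e(\beta_\ell)$, while the second product in \eqref{e:rho} decreases in $\beta$. As $(\beta/\beta_\ell)^\ell\le2$, the claim follows from (b) and \eqref{e:chi}.

It remains to pass to infinite $G$ in Lemma \ref{l:dec}. By (a) and (b), the sum of $\rho^A_G(\gamma)\,\#\{i:\gamma_i=z\}$ over the paths in that lemma is at most $C\sum_{a\in A}\tau_\beta(x,z)\tau_\beta(z,a)$. This is summable in $z$, uniformly in $G$. So paths that are long, or that leave a large box, carry uniformly small weight, and we may take the limit term by term.
\end{proof}

We refer to the following use of Lemma \ref{l:sum} as the \emph{chain rule}. Cut a path at some marked times, factorize its weight by (a), and sum over the pieces from last to first using (b) or (c). This is allowed because those bounds are uniform in $G$.

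For a finite set $S$, let $\psi_{S,\beta}$ be the following measure. The edges within $S^c$ have law $\phi_{S^c,\beta}$. Independently, each edge between $S$ and $S^c$ is open with probability $t_e$. Edges within $S$ are closed.

\begin{corr}[Comparisons]\label{c:cmp}\leavevmode
\begin{itemize}
\item[(a)] If $|A|=1$, then under $\P_\gamma$ the configuration $\omega^\circ=\omega\setminus\gamma$ is stochastically dominated by $\phi_G$.
\item[(b)] If $G=\Zd$ and $S$ is the vertex set of $\gamma$, then $\P_\gamma$ dominates $\psi_{S,\beta'}$ for all $\beta'\le\beta$.
\item[(c)] The mean of $|\Cc(A)|$ under $\phi^A_G$ is at most $|A|\chi(\beta)$.
\item[(d)] $\phi_G(x\conn y,\,x\conn z)\le C\sum_w\tau_\beta(x,w)\tau_\beta(w,y)\tau_\beta(w,z)$.
\item[(e)] For $y\notin S$ and $w\in S$, $\ \tau_\beta(y,w)\le C\sum_{b\notin S,\,u\in S}\phi_{S^c}(y\conn b)\,t_{bu}\,\tau_\beta(u,w)$.
\end{itemize}
\end{corr}

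Part (d) is the analogue of the tree-graph inequality \cite{AN}, and (e) is the Simon--Lieb inequality \cite{Lieb}.

\begin{proof}
Under any of our FK-Ising measures, the restriction to a set of edges dominates the product measure with parameters $t_e$. Given that restriction, the other edges dominate the free measure. This gives (a) and (b). Part (c) follows from Lemma \ref{l:dec} and $\rho_G^A\le\rho_G$.

For (d), decompose according to the path from $x$ to $y$. The vertex $z$ must be connected in $\omega^\circ$ to some vertex $w$ of $\gamma$, so (a) and the chain rule apply. For (e), cut the path from $y$ to $w$ at its first step $(b,u)$ into $S$. Use Lemma \ref{l:sum}(a) with $H=S^c$, and the proof of Lemma \ref{l:sum}(b) on the graph $S^c$.
\end{proof}

\section{Clusters grown from a wired set}\label{s:wired}

Set $\Lc(n)=1$ if $d>3\alpha$, and $\Lc(n)=(\log(e+n))^9$ if $d=3\alpha$. The main result of this section is the following.

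\begin{prop}[Size and depth, uniformly in the wired set]\label{p:wired}
For all $\beta<\beta_c$, all subgraphs $G$, all finite $A$, and all $n>0$ and $r\ge1$,
\begin{align}
\phi^A\big[\,|\Cc(A)|\,;\,|\Cc(A)|\le n\big]&\le C|A|\sqrt n\,\Lc(n),\label{e:trunc}\\
\phi^A_G\big(|\Cc(A)|\ge n\big)&\le C|A|\,n^{-1/2}\Lc(n),\label{e:tail}\\
\phi^A_G\big(\partial B_r(A)\ne\varnothing\big)&\le C|A|\,r^{-1}\Lc(r)^2.\label{e:int}
\end{align}
\end{prop}

Here $\phi[\,\cdot\,]$ denotes expectation. For a path $\gamma$ put
\[
m(\gamma)=|\gamma|+1,\qquad W(\gamma)=\frac1{m(\gamma)}\sum_{i,j=0}^{|\gamma|}K(\gamma_i-\gamma_j)\ge1 .
\]
The quantity $W$ measures how crowded the path is. We show that $W$ is usually small, and that many vertices attach to a path with small $W$.

\begin{lemma}[Paths are not crowded]\label{l:W}
For $\ell\ge1$, the sum of $\rho(\gamma)W(\gamma)^9$ over the paths from $0$ with $\ell\le m(\gamma)<2\ell$ is at most $C\ell\Lc(\ell)$.
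\end{lemma}

\begin{lemma}[Mass attached to a path]\label{l:mass}
Let $\gamma$ be a path with vertex set $S$, and let $1\le n\le\chi(\beta)^2$. There is $\beta'\le\beta$ such that $X=|\Cc(S)|$ satisfies
\[
\psi_{S,\beta'}(X\le n)\le C\,W(\gamma)^9\,n\,m(\gamma)^{-2}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:wired} subject to Lemmas \ref{l:W} and \ref{l:mass}]
The bound \eqref{e:trunc} is trivial for $n<1$, and follows from Corollary \ref{c:cmp}(c) for $n>\chi(\beta)^2$. Otherwise, write its left side as $\sum_y\phi^A(y\conn A,\,|\Cc(A)|\le n)$ and apply Lemma \ref{l:dec} to each term. Use $\rho^A\le\rho$, Corollary \ref{c:cmp}(b) and Lemma \ref{l:mass}. By translation invariance, summing over the paths that end at a given vertex of $A$ is the same as summing over the paths that start at $0$. So the left side of \eqref{e:trunc} is at most
\[
|A|\sum_{\gamma\text{ from }0}\rho(\gamma)\min\Big\{1,\frac{CW(\gamma)^9n}{m(\gamma)^2}\Big\}
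\le C|A|\Big(\sqrt n+\sum_{\ell=2^k\ge\sqrt n/2}\frac{n\Lc(\ell)}{\ell}\Big),
\]
by Lemmas \ref{l:sum}(c) and \ref{l:W}. This proves \eqref{e:trunc}.

The cluster $\Cc(A)$ is a.s.\ finite. Splitting its size into the ranges $[2^kn,2^{k+1}n)$ gives \eqref{e:tail} for $G=\Zd$, and monotonicity gives it for all $G$.

For \eqref{e:int} we use the recursion of \cite{KN}, with the supremum extended to wired sets. Let $\Gamma(r)$ be the supremum over $\beta<\beta_c$, $G$ and $A$ of $|A|^{-1}\phi^A_G(\partial B_r(A)\ne\varnothing)$. Let $\delta\in(0,1]$. If $|\Cc(A)|<\delta r^2$, there is a first $j\in[r,2r]$ with $|\partial B_j(A)|\le\delta r$. This $j$ is found by revealing only the edges touching $B_{j-1}(A)$. Given those edges, the rest of the configuration is an FK-Ising model on a subgraph, with $\partial B_j(A)$ wired. It extends for $r$ further levels with probability at most $\delta r\Gamma(r)$. Together with \eqref{e:tail}, this gives
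\[
\Gamma(3r)\le\frac{C\Lc(r)}{\sqrt\delta\,r}+\delta r\,\Gamma(r)^2 .
\]
Suppose that $\Gamma(r)\le\kappa_r/r$, where $\kappa_r=\kappa\Lc(r)^2$, and take $\delta=1/(6\kappa_r)$. If $\kappa$ is a large enough constant, we get $\Gamma(3r)\le\kappa_r/(3r)\le\kappa_{3r}/(3r)$. Since $\Gamma(1)\le1$ and $\Gamma$ is non-increasing, \eqref{e:int} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:W}]
By Jensen's inequality,
\[
W(\gamma)^9\le\frac C\ell\sum_i\Big(\sum_{j\ge i}K(\gamma_j-\gamma_i)\Big)^9\le\frac C\ell\sum_{i\le j_1\le\dots\le j_9}\ \prod_{k=1}^9K(\gamma_{j_k}-\gamma_i).
\]
Apply the chain rule at the times $i,j_1,\dots,j_9$. Every piece has length less than $2\ell$. The first and last pieces contribute $C\ell$ each. Each of the nine middle pieces contributes at most $C\Theta$, where
\[
\Theta=\sup_x\sum_y\tau_{\beta_{2\ell}}(x,y)K(y).
\]
The total is at most $C\ell\Theta^9$.

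If $d>3\alpha$, then $\Theta\le C$ by \eqref{e:conv}. If $d=3\alpha$, the terms with $\jb y>\ell^{1/\alpha}$ contribute at most $C\chi(\beta_{2\ell})/\ell\le C$. For the other terms use
\[
g(y-x)K(y)\le g(y-x)^{3/2}+K(y)^3\le C\jb{y-x}^{-d}+C\jb y^{-d}.
\]
This gives $\Theta\le C\log(e+\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mass}]
Write $m=m(\gamma)$ and $W=W(\gamma)$. We first estimate the mean and variance of $X$ for an arbitrary $\beta'\le\beta$. Put $s=\chi(\beta')$; the quantities $t_e$, $\tau$ and $\phi$ below are taken at $\beta'$, and $\E$ refers to $\psi_{S,\beta'}$.

For $y\notin S$, let $N_y$ be the number of open edges $(u,b)$ with $u\in S$, $b\notin S$ and $b\conn y$ in $S^c$. For $y\in S$ let $N_y=1$. Then $X=\sum_y\1\{N_y\ge1\}$. Also
\[
\sum_y\E N_y=\sum_{u\in S}a(u),\qquad\text{where}\quad a(u)=1+\sum_{b,y\notin S}t_{ub}\,\phi_{S^c}(b\conn y)\le Cs .
\]
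Let $U(y)=\sum_i\tau(y,\gamma_i)$, so that $\sum_yU(y)=sm$ and $\sum_yU(y)^2\le CmW$. By Corollary \ref{c:cmp}(e) and Cauchy--Schwarz,
\[
sm\le C\sum_{u\in S}a(u)U(u)\le C\Big(s\sum_{u\in S}a(u)\Big)^{1/2}(mW)^{1/2}.
\]
Hence $\sum_y\E N_y\ge csm/W$. By Corollary \ref{c:cmp}(d) and \eqref{e:conv},
\[
\sum_y\E N_y^2\le Csm+Cs\sum_{u,u'\in S}\sum_{b,b'}t_{ub}t_{u'b'}K(b-b')\le CsmW .
\]
Another application of Cauchy--Schwarz gives, for some $c_1\in(0,1]$,
\begin{equation}\label{e:mean}
\E X\ge\frac{(\sum_y\E N_y)^2}{\sum_y\E N_y^2}\ge\frac{c_1sm}{W^3}.
\end{equation}

For the variance, let $I_y=\1\{N_y\ge1\}$ for $y\notin S$. Condition on the cluster of $y$ in $S^c$ and on its edges to $S$. What remains is a free FK-Ising model on a smaller graph, with independent edges to $S$. So for $y'$ outside this cluster, the conditional mean of $I_{y'}$ is at most $\E I_{y'}$. Therefore $\mathrm{Cov}(I_y,I_{y'})\le\E[I_y;\,y\conn y'\text{ in }S^c]$, and Corollary \ref{c:cmp}(d) yields
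\begin{equation}\label{e:var}
\mathrm{Var}\,X\le\sum_{u\in S}\sum_{b\notin S}t_{ub}\sum_{y,y'}\phi_{S^c}(b\conn y,\,b\conn y')\le Cms^3 .
\end{equation}

We now choose $\beta'$. Since $K(0)\ge1$, at most $mW$ pairs $(i,j)$ have $\gamma_i=\gamma_j$, so $X\ge|S|\ge m/W$. We may therefore assume that $m\le Wn$. We may also assume that $W^9n\le c_1^2m^2/4$, since the claim is otherwise trivial. Then
\[
s:=\frac{2W^3n}{c_1m}\qquad\text{satisfies}\qquad1\le s\le\sqrt n\le\chi(\beta),
\]
so $s=\chi(\beta')$ for some $\beta'\le\beta$. With this choice $\E X\ge2n$. By Chebyshev's inequality, \eqref{e:mean} and \eqref{e:var},
\[
\psi_{S,\beta'}(X\le n)\le\frac{4\,\mathrm{Var}\,X}{(\E X)^2}\le\frac{CsW^6}m\le\frac{CW^9n}{m^2}.\qedhere
\]
\end{proof}

\section{Intrinsic distances: proof of Theorems \ref{th:good} and \ref{th:exp}}\label{s:int}

By Lemma \ref{l:dec}, $\Q_\beta$ can be sampled in two steps. First choose a path $\gamma$ from $0$ that visits its last vertex only once, with probability $\rho(\gamma)/\chi(\beta)$. Then sample $\omega$ from $\P_\gamma$. We write $\Q_\beta$ for the joint law as well, and call $\gamma$ the \emph{backbone}. In the chain rule, the last piece cancels the normalization. Thus, for every non-negative function $\Psi$ of paths,
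\begin{equation}\label{e:cancel}
\Q_\beta\Big[\sum_{j=0}^{|\gamma|}\Psi(\gamma_0,\dots,\gamma_j)\Big]\le C\sum_{\gamma'\text{ from }0}\rho(\gamma')\Psi(\gamma').
\end{equation}
Also $\Q_\beta(|\gamma|\le\ell)\le C\ell/\chi(\beta)$, which tends to $0$ as $\beta\uparrow\beta_c$.

By \eqref{e:cancel} and Corollary \ref{c:cmp}(a), $\Q_\beta(e\text{ open})\le CJ_e$ for every edge $e$. The same bound holds for $\phi_\beta$. So the limiting graphs are locally finite, with $\Eiic[\deg_\omega(0)]\le C$, and long edges at a given vertex are uniformly unlikely. It follows that the law of $B_r$, together with the open edges touching it, converges in total variation. This applies both to $\phi_\beta\to\phi_{\beta_c}$ and to $\Q_\beta\to\Piic$ along the defining sequence. In particular, \eqref{e:tail} and \eqref{e:int} hold for $\phi_{\beta_c}$.

\subsection{The lower bound on the volume}
Let $\Fc_j$ be generated by the states of the edges touching $B_{j-1}$. The next lemma follows the thin-level argument of \cite{KN,HHH}.

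\begin{lemma}[From the critical measure to the IIC]\label{l:transfer}
For $r\ge1$, $v>0$ and $F\in\Fc_r$,
\[
\Piic\big(F\cap\{|B_{2r}|\le v\}\big)\le\frac vr\,\phi_{\beta_c}\big(F\cap\{\partial B_r\ne\varnothing\}\big).
\]
\end{lemma}

\begin{proof}
Let $j$ be the first level in $(r,2r]$ with $|\partial B_j|\le v/r$. Let $F'\in\Fc_j$ be the event that $F$ occurs, $j$ exists and $|B_j|\le v$. It contains $F\cap\{|B_{2r}|\le v\}$. By the domain Markov property and Corollary \ref{c:cmp}(c),
\[
\Q_\beta(F')=\frac{\phi_\beta[\,|\Cc|\,;F']}{\chi(\beta)}\le\frac v{\chi(\beta)}+\phi_\beta\big[\,|\partial B_j|\,;F'\big]\le\frac v{\chi(\beta)}+\frac vr\,\phi_\beta\big(F\cap\{\partial B_r\ne\varnothing\}\big).
\]
Now let $\beta\uparrow\beta_c$.
\end{proof}

Taking $F$ to be the sure event and using \eqref{e:int}, we find
\begin{equation}\label{e:vlow}
\Piic(|B_{2r}|\le v)\le Cv\,r^{-2}\Lc(r)^2 .
\end{equation}
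In particular, $\Cc$ is $\Piic$-a.s.\ infinite.

\subsection{Shortcuts}
For the rest of this section $d>3\alpha$. Fix $a\in(0,1]$ with $(3+a)\alpha<d$, and let $1\le M\le\ell$ be integers.

Call a pair of times $i<j$ a \emph{shortcut} if $\gamma_i\conn\gamma_j$ in $\omega^\circ=\omega\setminus\gamma$. This includes the case $\gamma_i=\gamma_j$. A shortcut is \emph{long} if $j-i>M$. Step $k$ of $\gamma$ is \emph{bypassed} if $i<k\le j$ for some long shortcut $(i,j)$. Let $h(k)$ be the number of steps in $[1,k\wedge\ell]$ that are not bypassed. Define
\[
\mathcal E=\{|\gamma|\ge\ell+M\}\cap\{h(\ell)\ge\ell/2\}.
\]

\begin{lemma}[Few steps are bypassed]\label{l:short}
We have $\limsup_{\beta\uparrow\beta_c}\Q_\beta(\mathcal E^c)\le CM^{-a}$.
\end{lemma}

\begin{proof}
The chain rule gives $\sum_{\gamma':x\to x+z}\rho_G(\gamma')|\gamma'|^k\le Cg^{*(k+1)}(z)$ for $k=1,2$. By H\"older's inequality and \eqref{e:conv}, the same sum with exponent $1+a$ is at most $C\jb z^{(2+a)\alpha-d}$. Hence, uniformly in $G$ and $x$,
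\[
\sum_z g(z)\sum_{\substack{\gamma':x\to x+z\\|\gamma'|>M}}\rho_G(\gamma')|\gamma'|\le CM^{-a}\sum_z\jb z^{(3+a)\alpha-2d}\le CM^{-a}.
\]
By Corollary \ref{c:cmp}(a), given $\gamma$, the pair $(i,j)$ is a shortcut with probability at most $Cg(\gamma_j-\gamma_i)$. It bypasses at most $j-i$ steps. So the mean number of bypassed steps in $[1,\ell]$ is at most
\[
C\,\Q_\beta\Big[\sum_{i<\ell}\ \sum_{j>i+M}(j-i)\,g(\gamma_j-\gamma_i)\Big]\le C\ell M^{-a},
\]
by \eqref{e:cancel}, the previous display and Lemma \ref{l:sum}(c). Markov's inequality completes the proof.
\end{proof}

\begin{lemma}[A set that is hard to leave]\label{l:set}
On $\mathcal E$ there is a set $D\ni0$ with the following properties.
\begin{itemize}
\item[(a)] $D$ is a union of $\omega^\circ$-clusters of vertices $\gamma_i$ with $i<\ell$. If $\gamma_j\in D$, then $j<\ell+M$.
\item[(b)] $B_r\subset D$ whenever $r(M+1)<\ell/2$.
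\item[(c)] $\Reff(0,D^c)\ge c\ell/M^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Every $x\in\Cc$ is connected to $\gamma$ in $\omega^\circ$. Let $i(x)$ be the least $i$ with $x\conn\gamma_i$ in $\omega^\circ$, and put $f(x)=h(i(x))$. Then $f(0)=0$, $f\le h(\ell)$, and $f$ is constant across the edges of $\omega^\circ$.

Consider a time $j$ and let $i=i(\gamma_j)$. If $j-i>M$, then $(i,j)$ is a long shortcut, so $h(i)=h(j)$. Otherwise $h(j)-h(i)\le M$. In both cases $h(j)-M\le f(\gamma_j)\le h(j)$. Hence $f$ changes by at most $M+1$ along each step of $\gamma$. The same two cases show that $f(\gamma_j)=h(\ell)$ for $j\ge\ell+M$.

Let $D=\{x\in\Cc:f(x)<h(\ell)\}$. Properties (a) and (b) are now immediate. The Dirichlet energy of $f$ is at most $(\ell+M)(M+1)^2$, and $f=h(\ell)\ge\ell/2$ on $\Cc\setminus D$. So (c) follows from the Dirichlet principle.
\end{proof}

\subsection{Completion of the proofs}

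\begin{proof}[Proof of Theorem \ref{th:good}]
The lower bound on $V(B_r)$ follows from \eqref{e:vlow}, since $V(B_r)\ge|B_r|$. The other two bounds concern the edges touching $B_r$. It therefore suffices to prove them under $\Q_\beta$, up to errors that vanish as $\beta\uparrow\beta_c$.

\emph{Upper bound on the volume.} We first pass from vertices to degrees. Fewer than $|\Cc|$ open edges of $\Cc$ lie on no cycle. Closing an edge $e$ that lies on a cycle leaves the vertex sets of all clusters unchanged, and divides the weight by $p_e/(1-p_e)\le CJ_e$. Hence
\[
\phi_\beta[V(\Cc);|\Cc|\le u]\le C\phi_\beta[\,|\Cc|\,;|\Cc|\le u]\le C\sqrt u
\]
by \eqref{e:trunc}. Together with \eqref{e:tail} and Markov's inequality, this shows that for any vertices $x_0,\dots,x_{\ell-1}$,
\begin{equation}\label{e:V}
\phi_\beta\Big(\sum_{i<\ell}V(\Cc(x_i))>u\Big)\le C\ell/\sqrt u .
\end{equation}

Take $M=\lfloor\lambda^{1/4}\rfloor$ and $\ell=4r(M+1)$. On $\mathcal E$ we have $B_r\subset D$. By Lemma \ref{l:set}(a), $V(D)$ is at most $2(\ell+M)$ plus the sum over $i<\ell$ of the volumes, in $\omega^\circ$, of the clusters of the $\gamma_i$. For large $\lambda$ the first term is below $\lambda r^2/2$. The second is an increasing function of $\omega^\circ$, so Corollary \ref{c:cmp}(a) and \eqref{e:V} apply to it with $u=\lambda r^2/2$. With Lemma \ref{l:short}, this gives
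\[
\Piic(V(B_r)>\lambda r^2)\le C\lambda^{-a/4}+C\lambda^{-1/4}.
\]

\emph{Lower bound on the resistance.} We always have $\Reff(0,B_r^c)\ge1/\deg_\omega(0)$. If $r\le\lambda^{3/4}$, this is at least $r/\lambda$ except with probability $C\lambda^{-1/4}$.

If $r>\lambda^{3/4}$, take $M=\lfloor\lambda^{1/8}\rfloor$ and $\ell=\lfloor r\lambda^{-1/2}\rfloor\ge M$. On $\mathcal E$, for large $\lambda$,
\[
\Reff(0,D^c)\ge cr\lambda^{-3/4}\ge r/\lambda .
\]
It remains to show that $D\subset B_r$ is likely.

Call a vertex a \emph{root} if it equals $\gamma_j$ for some $j<\ell+M$, or is joined to such a $\gamma_j$ by an open edge of $\tilde\gamma\setminus\gamma$. Given $x\in D$, follow a path in $\omega^\circ$ from $x$ until it first meets $\gamma$. It does so at some $\gamma_j$ with $j<\ell+M$, by Lemma \ref{l:set}(a), and only its last edge can belong to $\tilde\gamma$. So $x$ lies in the $\omega'$-cluster of a root, where $\omega'$ is as in Lemma \ref{l:dec}.

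Each root is within distance $\ell+M\le r/2$ of $0$. Given $\gamma$, the roots are independent of $\omega'$, and their mean number is at most $C\ell$. By \eqref{e:int} with $G=\Zd\setminus\tilde\gamma$, the probability that the $\omega'$-cluster of some root reaches $\omega'$-distance $r/2$ from that root is at most $C\ell/r$. Outside this event, $D\subset B_r$. Therefore
\[
\Piic\big(\Reff(0,B_r^c)<r/\lambda\big)\le C\lambda^{-a/8}+C\lambda^{-1/4}.
\]
The theorem follows with $q=a/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exp}]
The upper bounds are \eqref{e:tail} and \eqref{e:int}. By \eqref{e:vlow} and Theorem \ref{th:good}, there is a constant $\lambda$ such that, for every $r$, the event $\{|B_r|\ge r^2/\lambda,\ |B_{2r}|\le\lambda r^2\}$ has $\Piic$-probability at least $1/2$. Lemma \ref{l:transfer} then gives
\[
\phi_{\beta_c}\big(|B_r|\ge r^2/\lambda,\ \partial B_r\ne\varnothing\big)\ge\frac1{2\lambda r}.
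\]
This implies both lower bounds.
\end{proof}

\section{Extrinsic distances: proof of Theorem \ref{th:ext}}\label{s:ext}

As in \cite{HHH}, we work with the set $U_R$ of vertices connected to $0$ inside $\Lambda_R$. The Green function of the walk killed on leaving $\Lambda_R$, started at $0$, is at most $\Reff(0,\Lambda_R^c)$. Therefore
\[
E^0_\omega T_{\Lambda_R}\le\Reff(0,\Lambda_R^c)\,V(U_R)\le2d\,|U_R|\,d_\omega(0,\Lambda_R^c).
\]
Both factors on the right depend on finitely many edges. Corollary \ref{c:cmp}(d) gives
\[
\Q_\beta[\,|U_R|\,]\le C\sum_{y\in\Lambda_R}K(y)\le CR^4 .
\]
The backbone ends in $\Lambda_R$ with probability at most $|\Lambda_R|/\chi(\beta)\to0$. If it ends elsewhere, then $d_\omega(0,\Lambda_R^c)\le\#\{j:\gamma_j\in\Lambda_R\}$, and this count has mean at most $CR^2$ by \eqref{e:cancel}. Hence
\begin{equation}\label{e:up}
\Piic\big(E^0_\omega T_{\Lambda_R}>\lambda^2R^6\big)\le C/\lambda .
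\end{equation}

For the lower bound, let $R\ge\lambda\ge1$ and $r=\lfloor R^2/\lambda^2\rfloor$. Apply Lemma \ref{l:transfer} with $F=\{B_r\not\subset\Lambda_R\}$ and $v=\lambda r^2$. By Theorem \ref{th:good} and \eqref{e:arm},
\begin{equation}\label{e:in}
\Piic(B_r\not\subset\Lambda_R)\le\Piic(|B_{2r}|>\lambda r^2)+C\lambda rR^{-2}\le C\lambda^{-q}.
\end{equation}
When $B_r\subset\Lambda_R$ we have $T_{\Lambda_R}\ge T_{B_r}$. When $R<\lambda$ we simply use $T_{\Lambda_R}\ge1$. So \eqref{e:up}, \eqref{e:in} and Theorem \ref{th:AO}(a) show that $E^0_\omega T_{\Lambda_R}$ is of order $R^6$.

For the almost sure statement, take $R=2^k$ and $\lambda=k^{2/q}$ in \eqref{e:up} and \eqref{e:in}. Then use the Borel--Cantelli lemma, Theorem \ref{th:AO}(b) and monotonicity in $R$. \qed

\section{The upper critical dimension: proof of Theorem \ref{th:six}}\label{s:six}

In this section the model is nearest-neighbour and $d=6$, so that $g(x)=\jb x^{-4}$ and $\Lc(n)\asymp(\log n)^9$ for large $n$. Let $N_n$ be the number of open edges whose removal leaves $0$ in a cluster of at most $n$ vertices. We set $N_n=0$ if $|\Cc|\le2n$. This random variable depends on finitely many edges.

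On the IIC, every infinite self-avoiding path from $0$ crosses all of these edges, so they lie in series. Let $S$ be the cluster of $0$ after the last of them is removed. Then $|S|\le n$, and
\begin{equation}\label{e:series}
N_n\le n,\qquad\Reff(0,S^c)\ge N_n,\qquad B_{N_n-1}\subset S .
\end{equation}

\begin{lemma}[Many pivotal edges]\label{l:piv}
There is $c>0$ such that, for all large $n$,
\[
\Piic\big(N_n\ge c\sqrt n\,(\log n)^{-10}\big)\ge c(\log n)^{-38}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf G\asymp g$ be the Green function of simple random walk on $\mathbb Z^6$. We use two standard facts about the capacity of a finite set $Y$ \cite{LL}. There is a measure $\mu$ on $Y$ of total mass $\mathrm{cap}(Y)$ with $\mathsf G*\mu\le1$ everywhere. Also,
\[
\mathrm{cap}(Y)\ge\frac{|Y|^2}{\sum_{w,w'\in Y}\mathsf G(w-w')}.
\]

Opening an edge $e$ between two distinct clusters multiplies the weight of a configuration by $t_e/(1-t_e)\ge t_e$. Consider the edges counted by $N_n$ whose far side has more than $2n$ vertices. Closing such an edge and using the domain Markov property, we get
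\[
\Q_\beta[N_n]=\frac{\phi_\beta[\,|\Cc|N_n]}{\chi(\beta)}\ge\frac1{\chi(\beta)}\,\phi_\beta\Big[\sum_{u\in\Cc,\,b\notin\Cc}t_{ub}\Big(\sum_y\phi_{\Cc^c}(b\conn y)-2n\Big)\,;\,|\Cc|\le n\Big].
\]
Let $Y=\Cc\cap\Lambda_R$, with $R$ chosen below, and let $\mu$ be as above. Apply Corollary \ref{c:cmp}(e) to the set $\Cc$, integrate over $w$ with respect to $\mu$, and sum over $y$. Since $\tau_\beta\le C\mathsf G$, we find that on $\{|\Cc|\le n\}$,
\[
\chi(\beta)\,\mathrm{cap}(Y)\le Cn+C\sum_{u\in\Cc,\,b\notin\Cc}t_{ub}\sum_y\phi_{\Cc^c}(b\conn y).
\]
The term $Cn$ accounts for $y\in\Cc$. Combine the last two displays, let $\beta\uparrow\beta_c$, and use Cauchy--Schwarz:
\begin{equation}\label{e:cap}
\Eiic[N_n]\ge c\,\phi_{\beta_c}[\mathrm{cap}(Y);|\Cc|\le n]\ge c\,\frac{\phi_{\beta_c}[\,|Y|\,;|\Cc|\le n]^2}{\phi_{\beta_c}\big[\sum_{w,w'\in Y}\mathsf G(w-w')\big]}.
\end{equation}

Corollary \ref{c:cmp}(d) extends to $\beta_c$ by monotone convergence. So the denominator is at most
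\[
C\sum_zg(z)\sum_{w,w'\in\Lambda_R}g(w-z)g(w'-z)g(w-w')\le CR^2\log R .
\]
Indeed, the inner sum is $O(\log R)$ for $z\in\Lambda_{2R}$, and $O(R^8\jb z^{-8})$ otherwise. In the same way $\phi_{\beta_c}[\,|Y|^2]\le CR^6$.

By \eqref{e:low}, $\phi_{\beta_c}[\,|Y|\,]\ge cR^2$. By Cauchy--Schwarz and \eqref{e:tail},
\[
\phi_{\beta_c}[\,|Y|\,;|\Cc|>n]\le CR^3n^{-1/4}\Lc(n)^{1/2}.
\]
Take $R$ to be a small constant times $n^{1/4}\Lc(n)^{-1/2}$. Then the numerator in \eqref{e:cap} is at least $cR^4$, and
\begin{equation}\label{e:EN}
\Eiic[N_n]\ge c\sqrt n\,(\log n)^{-10}.
\end{equation}

On the other hand, \eqref{e:series} and \eqref{e:vlow} give $\Piic(N_n\ge k)\le Cnk^{-2}(\log n)^{18}$ for $k\ge3$. So the values of $N_n$ above $k_1=C'\sqrt n\,(\log n)^{28}$ contribute at most half of the lower bound in \eqref{e:EN}, if $C'$ is large. The values below a quarter of that bound contribute at most a quarter of it. The remaining values therefore have probability at least $c\sqrt n\,(\log n)^{-10}/k_1$, as claimed.
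\end{proof}

\begin{proof}[Proof of Theorem \ref{th:six}]
We use the standard estimate
\begin{equation}\label{e:loc}
\sum_{j=0}^mp_j(0,0)\le r+\frac{m+1}{V(B_r)}.
\end{equation}
To see it, choose $y\in B_r$ with $\sum_{j\le m}p_j(0,y)\le(m+1)/V(B_r)$. The visits to $0$ before the walk hits $y$ contribute at most $\Reff(0,y)\le r$. The later visits contribute at most $\sum_{j\le m}p_j(y,0)$, and $p_j$ is symmetric.

\emph{Upper bounds.} Since $p_{2j}(0,0)$ is non-increasing in $j$, \eqref{e:loc} gives $p_{2m}(0,0)\le r/m+2/|B_r|$. Splitting the value of $|B_r|$ into dyadic ranges and using \eqref{e:vlow}, we get $\Eiic[1/|B_r|]\le Cr^{-2}(\log r)^{19}$. Take $r=\lceil m^{1/3}\rceil$ to obtain the annealed upper bound. The almost sure bound follows from Markov's inequality, the Borel--Cantelli lemma along powers of $2$, and monotonicity, after increasing $\kappa$ if necessary.

\emph{Lower bound.} Let $k=c\sqrt n\,(\log n)^{-10}$ be the threshold in Lemma \ref{l:piv}. Put $r=\lfloor k/4\rfloor$ and $v=n(\log n)^{-80}$. By \eqref{e:vlow}, $\Piic(|B_r|\le v)\le C(\log n)^{-42}$. So for large $n$, with probability at least $c(\log n)^{-38}$, both $N_n\ge k$ and $V(B_r)\ge v$.

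Work on this event, and let $m+1\le kv/4$. The Green function of the walk killed on leaving $S$ equals $\Reff(0,S^c)$ at $(0,0)$, and is no larger at $(y,0)$ for any $y$. Splitting it at time $m$ and using \eqref{e:loc},
\[
\Reff(0,S^c)\le\frac k2+P^0_\omega(T_S>m)\,\Reff(0,S^c).
\]
Since $\Reff(0,S^c)\ge k$ by \eqref{e:series}, it follows that $P^0_\omega(T_S>m)\ge1/2$. By Cauchy--Schwarz,
\[
p_{2m}(0,0)\ge\frac{P^0_\omega(X_m\in S)^2}{V(S)}\ge\frac1{48n}.
\]
Thus $\Eiic[p_{2m}(0,0)]\ge cn^{-1}(\log n)^{-38}$ whenever $m\le cn^{3/2}(\log n)^{-90}$. Given a large $m$, take the least such $n$. It satisfies $n\le Cm^{2/3}(\log m)^{60}$, and the lower bound follows.
\end{proof}

\end{document}
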